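# Efficiency of Cross-Validation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The limit theory of cross-validation says how accurate the cross-validated risk is. It does not say whether another use of the same data would be more accurate. For a large class of learning algorithms we prove that leave-one-out cross-validation is asymptotically efficient, with the exact constant, among all estimators. The result is a convolution theorem: on every small neighbourhood of the data distribution there is a prior under which the leave-one-out error is asymptotically Gaussian and independent of the whole sample. Hence no estimator improves on leave-one-out throughout the neighbourhood. This holds for the risk of the fitted model and for the expected risk. One observation may move the loss by order $n^{-1/2}$, a regime in which the error need not be asymptotically linear and classical efficiency theory does not apply. We verify the conditions for nearest neighbour rules and, for the first target, for penalized logistic and robust regression in proportional dimension. Three counter-examples show that cross-validation can be beaten when a condition is dropped.

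## 1 Introduction

Let $X_1,\dots,X_n$ be independent observations with unknown law $Q$. Write $\mathcal L(z;D)$ for the loss at $z$ of the model that an algorithm fits to a data set $D$. Predictive performance is described by the risk of the fitted model and by its expectation:

$$R_Q(X_{1:n})=\int\mathcal L(z;X_{1:n})\,Q(dz),\qquad \bar R_Q=\mathbb E_Q R_Q(X_{1:n}).$$

Both are commonly estimated by cross-validation, whose extreme form is the leave-one-out risk

$$\hat R_{\rm loo}=\frac1n\sum_{i\le n}\mathcal L(X_i;X_{1:n\setminus i}).$$

Austern and Zhou [1] found the limit law of the cross-validated risk and measured its speed-up over a train-test split. The split is only one competitor. One may also use ten folds, repeated splits, the bootstrap rules proposed as improvements on cross-validation [9], or a formula tailored to the algorithm. Leave-one-out is often thought to pay for its small bias with a large variance. What is the best accuracy that any method can reach, and does cross-validation reach it?

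For very stable algorithms, classical theory suggests the answer. If one observation changes the loss by $o(n^{-1/2})$, the error is asymptotically a sample mean [3], and sample means are efficient [21]. For nearest neighbour rules, or regression in dimension proportional to $n$, the change is typically of order $n^{-1/2}$. The error then contains degenerate U-statistics of higher order that contribute to its variance. The Hájek–Le Cam bound sees only the linear term, and one might hope to remove the others by accepting some bias.

We show that they cannot be removed. Section 2 states a convolution theorem for each target. Section 3 deduces exact lower bounds for estimators and confidence intervals. The competitors may be biased, may know the algorithm and the neighbourhood, and may use unlimited computation. Section 4 gives examples and counter-examples, and Section 5 the proofs.

The least favourable prior is built in two stages. We first perturb the masses of order $n$ small cells independently. We then find a polynomial in these masses whose posterior mean nearly equals that of the leave-one-out error, and flatten the prior along this one nonlinear direction. This removes the information that the data carried about the error.

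### 1.1 Related work

The central limit theorems of [1] were extended by Bayle et al. [3] and Lei [13]. Fava [10] recently proved one that allows instability of order $n^{-1/2}$. Rahnama Rad, Zhou and Maleki [18] bound the mean squared error of leave-one-out in proportional dimension. Iyengar, Lam and Wang [11] compare leave-one-out, $K$-fold and plug-in estimates. Bates, Hastie and Tibshirani [2] show that for least squares, cross-validation does not track the fluctuations of $R_Q(X_{1:n})$. The lower bounds of Nachum, Urbanke and Weinberger [16] concern cross-validation itself, and those of Luo and Barber [14] concern black-box tests. We know of no earlier theorem showing that cross-validation is optimal among all estimators for a general class of algorithms beyond the linear regime.

The closest results concern separable problems. For independent Poisson counts $\kappa_j$ with random means $\lambda_j$, Robbins and Zhang [19] and Zhang [23] prove that Robbins's "$u,v$" estimator of $\sum_j\lambda_ju(\kappa_j)$ is efficient. The Good–Turing estimator, which is leave-one-out for $\mathcal L(z;D)=\mathbb I(z\notin D)$, was recently shown to be asymptotically minimax [15]. We take from [19, 23] the use of Poisson mixtures and their completeness. The new difficulty is that the loss of a learning algorithm in one cell depends on the counts in all cells.

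Flattening a prior is Blyth's method [4]. Mixture priors give minimax rates for nonlinear functionals [20]. Operator norm criteria for normality appear in [5, 6, 17].

## 2 Main results

### 2.1 Notations and preliminaries

The Borel sample space, the measurable loss $\mathcal L$ and a reference law $P$ may all depend on $n$. Fix $\epsilon\in(0,1/2]$, arbitrarily small, and let

$$\mathcal B_n=\{Q:\ |dQ/dP-1|\le\epsilon\}.$$

For a function $h$ of a data set, put $\nabla_xh(D)=h(D+x)-h(D)$, where $D+x$ is $D$ with $x$ added. For fixed $D$, the kernels $(z,x)\mapsto\nabla_x\mathcal L(z;D)$ and $(x,x')\mapsto\nabla_x\nabla_{x'}R_Q(D)$ define integral operators on $L_2(P)$. We write their norms as $\|\nabla\mathcal L(D)\|_{\rm op}$ and $\|\nabla^2R_Q(D)\|_{\rm op}$.

In the hypotheses, $D\sim Q^m$ and $Z,X,X'\sim P$ are independent. All bounds are uniform over $Q\in\mathcal B_n$ and $n/2\le m\le2n$. Drawing $Z,X,X'$ from $Q$ changes only constants.

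An *$M$-grid* is a partition of the sample space into $Mn$ cells of equal $P$-mass. Given a grid, $\mathcal C$ records the cells containing $Z$, $X$ and the points of $D$. In conditions involving $\mathcal C$, the law $Q$ ranges only over members of $\mathcal B_n$ whose density is constant on cells.

Under a prior $\Pi$, we draw $Q\sim\Pi$ and then $X_{1:n}\sim Q^n$.

### 2.2 Convolution theorems

**Theorem 1.** *Suppose that the following holds.*

- $H_0$. *$\mathcal L(z;D)$ does not depend on the order of $D$.*
- $H_1$. $\|\mathcal L(Z;D)\|_{L_4}=O(1)$.
- $H_2$. $\sqrt n\,\|\nabla_X\mathcal L(Z;D)\|_{L_2}=O(1)$ *and* $n\,\|\nabla_X\nabla_{X'}\mathcal L(Z;D)\|_{L_2}=O(1)$.
- $H_3$. $n\,\mathbb E\|\nabla\mathcal L(D)\|_{\rm op}^2=o(1)$.
- $H_4$. *For each $\eta>0$ there are an integer $M$ and $M$-grids such that, for large $n$,*
$$\mathbb E\operatorname{Var}(\mathcal L(Z;D)\mid\mathcal C)+n\,\mathbb E\operatorname{Var}(\nabla_X\mathcal L(Z;D)\mid\mathcal C)\le\eta^2 .$$

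*Then there are priors $\Pi_n$ on $\mathcal B_n$, bounded numbers $v_n\ge0$ and, on an extension of the probability space, standard normal variables $\zeta_n$ independent of $X_{1:n}$, such that*

$$\big\|\sqrt n\,\big(\hat R_{\rm loo}-R_Q(X_{1:n})\big)-\sqrt{v_n}\,\zeta_n\big\|_{L_2}\to0 .$$

**Remark 1.** The main content is that $\zeta_n$ is independent of the sample. Thus the posterior law of the risk is asymptotically $\mathcal N(\hat R_{\rm loo},v_n/n)$.

**Remark 2.** Condition $H_2$ is the stability condition of [1] with $O(1)$ in place of $o(1)$, written for added rather than replaced points. Its first norm is the root mean square Hilbert–Schmidt norm of $\nabla\mathcal L(D)$. So $H_3$ asks of the operator norm what [1] asks of the Hilbert–Schmidt norm. Condition $H_4$ says that the algorithm has a resolution of order $n$ cells. It is automatic when $P$ is uniform on $Mn$ points.

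**Theorem 2.** *Suppose that $H_0$–$H_4$ hold, together with the following.*

- $H_5$. $n\|\nabla_XR_Q(D)\|_{L_4}=O(1)$ *and* $n^3\,\mathbb E\|\nabla^2R_Q(D)\|_{\rm op}^2=o(1)$. *Moreover, the grids in $H_4$ can be chosen so that* $n\,\mathbb E\operatorname{Var}(R_Q(D)\mid\mathcal C)\le\eta^2$.

*Then the conclusion of Theorem 1 holds with $\bar R_Q$ in place of $R_Q(X_{1:n})$, for other $\Pi_n$, $v_n$ and $\zeta_n$.*

**Remark 3.** Which target cross-validation estimates has been debated [2]. Under these conditions the same statistic is optimal for both.

## 3 Lower bounds for estimators and confidence intervals

Let $R$ denote the target of either theorem, and assume the conclusion of that theorem.

**Proposition 1.** *Let $T_n$ be any estimators.*

*(a) We have*
$$\liminf_n\ \sup_{Q\in\mathcal B_n}\ n\big\{\mathbb E_Q(T_n-R)^2-\mathbb E_Q(\hat R_{\rm loo}-R)^2\big\}\ge0 .$$
*If $n\mathbb E_{\Pi_n}(T_n-R)^2$ is bounded, it equals $v_n+n\mathbb E_{\Pi_n}(T_n-\hat R_{\rm loo})^2+o(1)$.*

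*(b) The inequality in (a) also holds with $n(\cdot)^2$ replaced by $w(\sqrt n\,|\cdot|)$, for any bounded, continuous, nondecreasing $w$.*

*(c) Suppose that intervals $I_n$ cover $R$ with probability at least $1-\alpha-o(1)$, uniformly on $\mathcal B_n$. Then*
$$\sqrt n\,\mathbb E_{\Pi_n}|I_n|\ge2\Phi^{-1}(1-\alpha/2)\sqrt{v_n}-o(1).$$

In particular, suppose that $n\mathbb E_Q(\hat R_{\rm loo}-R)^2$ is bounded away from zero on $\mathcal B_n$. Then

$$\inf_{T_n}\ \sup_{Q\in\mathcal B_n}\ \frac{\mathbb E_Q(T_n-R)^2}{\mathbb E_Q(\hat R_{\rm loo}-R)^2}\longrightarrow1 .$$

No choice of the number of folds, and no resampling or shrinkage scheme, gains a constant factor throughout the neighbourhood. Under $\Pi_n$, a competitor loses its mean squared distance from leave-one-out.

As with any efficiency bound, improvements remain possible at particular laws, or in a smaller model such as a Gaussian design.

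## 4 Examples

### 4.1 Example: penalized regression in high dimension

Let the observations be $(x,y)\in\mathbb R^p\times\mathbb R$. Fix $\tau>0$, and put

$$\hat\beta(D)=\arg\min_\beta\sum_{(x,y)\in D}\Psi(y,x^\top\beta)+\frac{n\tau}2\|\beta\|^2,\qquad \mathcal L((x,y);D)=L(y,x^\top\hat\beta(D)).$$

With derivatives taken in the second argument, assume that $\Psi$ is $C^3$ and

$$|\Psi'|\le C,\qquad0\le\Psi''\le C,\qquad|\Psi'''|\le C\Psi'',\qquad|L|,|L'|,|L''|\le C .$$

This covers logistic regression evaluated by the Brier score. It also covers log-cosh and pseudo-Huber regression evaluated by a smooth bounded loss. No model is assumed for $y$ given $x$.

**Proposition 2.** *(a) If $P$ is uniform on $Mn$ points and $\|\mathbb E_Pxx^\top\|_{\rm op}=O(1)$, then $H_0$–$H_4$ hold, whatever the dimension.*

*(b) Let $p=O(n)$, and let $P$ be any law with $\mathbb E_Pe^{(a^\top x)^2/C}\le2$ for all unit vectors $a$. Then the conclusions of Theorem 1 and Proposition 1 hold for the target $R_Q(X_{1:n})$, with $\mathcal B_n$ replaced by*

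$$\Big\{Q:\ \sup_{A\text{ half-space}}|Q(A)-P(A)|\le\epsilon,\quad\|\mathbb E_Qxx^\top-\mathbb E_Pxx^\top\|_{\rm op}\le\epsilon\Big\}.$$

The neighbourhood in (b) is a weak one, and the least favourable laws are discrete. We do not verify $H_5$ for this example.

### 4.2 Example: nearest neighbours

**Proposition 3.** *Let $P$ be a law on $[0,1]^d\times\{0,1\}$ whose covariate has a bounded density. Let $\mathcal L$ be the 0–1 loss of the $k$-nearest neighbour rule, with $k$ and $d$ fixed. Then $H_0$–$H_5$ hold.*

Thus the classical deleted estimate [8] is efficient for both targets, in every likelihood ratio ball around every such $P$.

### 4.3 Counter-examples and remarks on conditions

Each example below satisfies $H_0$–$H_4$ except for the condition named. In each, leave-one-out is beaten uniformly on $\mathcal B_n$.

**Without $H_3$.** Let $P$ be uniform on $2n$ points, half with value $1$ and half with value $-1$. Take $\mathcal L(z;D)=z\sin(\omega n^{-1/2}\sum_{x\in D}x)$, and put $\vartheta=\omega\sqrt n\bar X$. The training error $T=\bar X\sin\vartheta$ satisfies $n\mathbb E_Q(T-R_Q)^2\le1$. On the other hand,

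$$\hat R_{\rm loo}=T\cos(\omega/\sqrt n)-\cos\vartheta\,\sin(\omega/\sqrt n).$$

For $\omega\ge1$ and large $n$ we have $|\mathbb E_Qe^{2i\vartheta}|\le1/2$, so $\mathbb E_Q\cos^2\vartheta\ge1/4$. Hence $\sqrt n\|\hat R_{\rm loo}-R_Q\|_{L_2}\ge\omega/2-1-o(1)$, which is large when $\omega$ is.

**Without the second half of $H_2$.** Let $n$ be a fourth power, and let $P$ be uniform on $n$ points split into blocks of size $b=n^{3/4}$. Put $\mathcal L(z;D)=b^{-1/2}(-1)^{\#(D\cap B)}$, where $B$ is the block of $z$. Deleting a point flips its own loss, so

$$\|\hat R_{\rm loo}+R_Q\|_{L_2}\le b^{-1/2}\sum_B\sqrt{Q(B)/n}\le1/b .$$

The product of two block signs has mean $(1-2Q(B\cup B'))^n\ge0$ for large $n$, so $\mathbb E_QR_Q^2\ge1/n$. Thus $-\hat R_{\rm loo}$ has error $o(n^{-1/2})$, and $\hat R_{\rm loo}$ does not.

**Without $H_4$.** Let $P$ be uniform on $\{0,1\}^n$, and put $\mathcal L(z;D)=n^{-1/2}\sum_{x\in D}(-1)^{z\cdot x}$. The kernel $(-1)^{z\cdot x}$ has operator norm $2^{-n/2}$. So $R_Q$ is exponentially small in $L_2$, while $n\mathbb E_Q\hat R_{\rm loo}^2\to2$. The estimator $0$ wins.

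## 5 Proofs

### 5.1 Preliminary propositions

Constants $C$ do not depend on $n$. The norm $\|\cdot\|$ is Euclidean for vectors and arrays. Let $\mathcal W_2$ be the quadratic Wasserstein distance, and put

$$d(Y\mid\mathcal F)^2=\inf_{v\ge0}\ \mathbb E\,\mathcal W_2^2\big(\mathrm{Law}(Y\mid\mathcal F),\mathcal N(0,v)\big).$$

By the conditional quantile coupling, $d(Y\mid\mathcal F)$ is the infimum of $\|Y-\sqrt v\zeta\|_{L_2}$ over $v$ and over standard normal $\zeta$ independent of $\mathcal F$. It is therefore 1-Lipschitz in $Y\in L_2$, and it does not increase when $\mathcal F$ is reduced. Both theorems say that some priors make this distance tend to zero.

The first lemma is a form of the variance bound of Devroye and Wagner [8].

**Lemma 1.** *Let $h(z;D)$ be symmetric in $D$, and let $Z,X,X_1,X_2,\dots$ be i.i.d. with law $Q$. Put*
$$\Delta_m(h)=\sum_{i\le m}h(X_i;X_{1:m\setminus i})-m\int h(z;X_{1:m})Q(dz).$$
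*Then*
$$\|\Delta_m(h)\|_{L_2}\le\sqrt m\|h(Z;X_{1:m-1})\|_{L_2}+m\|\nabla_Xh(Z;X_{1:m-2})\|_{L_2}+m\|\nabla_Xh(Z;X_{1:m-1})\|_{L_2}.$$

*Proof.* Put $h_i=h(X_i;X_{1:m\setminus i})-\int h(z;X_{1:m\setminus i})Q(dz)$. The last term bounds the norm of $\Delta_m(h)-\sum h_i$.

For $i\ne j$, let $h_i^j$ be $h_i$ computed with $X_j$ also deleted. Both $h_j$ and $h_j^i$ are centred given the observations other than $X_j$, and $h_i^j$ does not involve $X_j$. Together with the symmetric statement, this gives

$$\mathbb Eh_ih_j=\mathbb E(h_i-h_i^j)(h_j-h_j^i)\le\|\nabla_Xh(Z;X_{1:m-2})\|_{L_2}^2 .$$

Now expand $\mathbb E(\sum h_i)^2$. ∎

#### A class of asymptotically Gaussian variables

Let $N=Mn$, and let $\xi_1,\dots,\xi_N$ be i.i.d. with a law that does not depend on $n$. Let $t$ be an array on $\{1,\dots,N\}^k$ that vanishes when two indices coincide. For bounded centred functions $\phi_1,\dots,\phi_k$, put

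$$I(t,\phi)=\sum_{j_1,\dots,j_k}t(j_1,\dots,j_k)\prod_i\phi_i(\xi_{j_i}).$$

Expanding the square shows that

$$\|I(t,\phi)\|_{L_2}\le\sqrt{k!}\,\|t\|\prod_i\|\phi_i\|_{L_2}.\tag{1}$$

A *flattening* of $t$ is a matrix obtained by splitting its $k$ slots into two nonempty groups. A sequence $t=t_n$ is *diffuse* if $\|t\|=O(1)$ and every flattening tends to zero in operator norm. For $k=1$ we require $\max|t|\to0$ in place of the second condition.

Let $\mathcal G$ be the linear space of sequences $Y=Y_n$ with the following property. For each $\eta>0$ there is a finite sum $Y'$ of terms $I(t,\phi)$, with $t$ diffuse and $\phi$ not depending on $n$, such that $\limsup\|Y-Y'\|_{L_2}\le\eta$.

**Lemma 2.** *Let $Y$ be a vector with entries in $\mathcal G$ whose covariance tends to $\Sigma$.*

*(a) $Y\to\mathcal N(0,\Sigma)$ in law, and $\|Y\|^2$ is uniformly integrable.*

*(b) Let $\xi_j=(\lambda_j,\kappa_j)$, and let $\mathcal F$ be $\sigma(\lambda)$ or $\sigma(\kappa)$. Then $\mathcal G$ is stable under $\mathbb E[\,\cdot\mid\mathcal F]$. If $\mathbb E[Y\mid\mathcal F]=0$, then $\mathrm{Law}(Y\mid\mathcal F)\to\mathcal N(0,\Sigma)$ in $\mathcal W_2$, in probability.*

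*Proof.* Part (a) is a variant of [6, 17]. It suffices to show that the joint cumulant of three or more terms $I(t_a,\phi_a)$ tends to zero.

By the Leonov–Shiryaev formula and independence, this cumulant is a fixed linear combination of sums $\sum\prod_at_a$. There is one sum for each partition of the slots that connects all the factors. The slots of a block share one summation index. Each block has at least two slots, and at most one from each factor.

We use a consequence of repeated Cauchy–Schwarz: if every index occurs in at least two factors, the sum is at most the product of the norms of the factors.

Suppose that some block has three or more slots. Fix its index $j$ and apply this bound to the other indices. What remains is a sum over $j$ of a product of at least three slice norms. One slice norm tends to zero uniformly in $j$ by diffuseness, and the product of the others has a bounded sum.

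Otherwise all blocks are pairs. By connectedness, some factor $t_a$ shares indices with two other factors. Contract it with one of them, $t_b$. The result has norm at most $\|t_b\|$ times the operator norm of a flattening of $t_a$, which tends to zero. Apply the bound to the remaining factors. This proves (a), since the approximations $Y'$ also have bounded fourth moments.

For (b), conditioning replaces each $\phi_i$ by its conditional mean, which gives stability. Now let $\xi_j^*$ be a conditionally independent copy of $\xi_j$ given $\mathcal F$, and let $Y^*=Y(\xi^*)$. The vectors $Y$ and $Y^*$ are uncorrelated. By (a) for the variables $(\xi_j,\xi_j^*)$,

$$\mathbb E\big|\mathbb E[e^{is^\top Y}\mid\mathcal F]\big|^2=\mathbb Ee^{is^\top(Y-Y^*)}\to e^{-s^\top\Sigma s}.$$

So the conditional characteristic function converges in $L_2$ to $e^{-s^\top\Sigma s/2}$. Uniform integrability upgrades weak convergence to convergence in $\mathcal W_2$. ∎

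#### The Poisson model

From now on $\lambda_j$ is uniform on $\Lambda=[(1-\epsilon/3)/M,(1+\epsilon/3)/M]$. Given $\lambda_j$, the count $\kappa_j$ is Poisson with mean $\lambda_j$. Put

$$\lambda_+=\sum_j\lambda_j,\qquad\nu=\sum_j\kappa_j,\qquad S=(\nu-n)/\sqrt n .$$

Then $S\in\mathcal G$ and $\operatorname{Var}S\ge1$. Let $1_j$ be the $j$th basis vector. Write $\partial_j=\partial/\partial\lambda_j$, $\nabla_jY=Y(\lambda,\kappa+1_j)-Y(\lambda,\kappa)$, and

$$\mathcal E(Y)=\sum_j\mathbb E\big[(\partial_jY)^2+(\nabla_jY)^2\big].$$

In Lemmas 3 and 4, the functions $Y$ and $f$ are affine in each $\lambda_j$ and of polynomial growth in $\kappa$.

**Lemma 3.** *We have $\operatorname{Var}Y\le C\mathcal E(Y)$. Suppose that $\mathbb EY=0$, that $\mathcal E(Y)=O(1)$, and that for all bounded centred $\phi_1,\dots,\phi_k$ the array*

$$t(j_1,\dots,j_k)=\mathbb E\Big[Y\prod_i\phi_i(\xi_{j_i})\Big],\qquad j_1,\dots,j_k\text{ distinct},\tag{2}$$

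*is diffuse. Then $Y\in\mathcal G$. The requirement $\|t\|=O(1)$ is automatic.*

*Proof.* Consider one cell. We claim that the functions $f(\lambda,k)$ with $\mathcal E(f)\le1$ and $\int_\Lambda f(\lambda,0)d\lambda=0$ form a relatively compact subset of $L_2$.

For each $k$, the Poisson weight $p_\lambda(k)$ is bounded below on $\Lambda$. So the functions $f(\cdot,k)$ are bounded in the Sobolev space $H^1(\Lambda)$, hence relatively compact in $L_2(\Lambda)$. For the tails, use

$$\big(f(\lambda,k)-f(\lambda,0)\big)^2\le\sum_{i<k}2^{k-i}\nabla f(\lambda,i)^2,\qquad\frac{p_\lambda(k)}{p_\lambda(i)}\le\frac{\lambda^{k-i}}{k\,(k-i-1)!}.$$

These give $\mathbb E[f^2\,\mathbb I(\kappa>K)]\le C/K$, and the claim follows.

Take an orthonormal basis $\phi_0=1,\phi_1,\dots$ of bounded functions of one cell. By compactness, $\operatorname{Var}f\le C\mathcal E(f)$. Also, the part of $f$ beyond $\phi_K$ has squared norm at most $\eta_K\mathcal E(f)$, where $\eta_K\to0$.

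Expand $Y$ in the product basis, and sum these two inequalities over the cells. The first gives $\operatorname{Var}Y\le C\mathcal E(Y)$. It also bounds the squared norm of the terms involving more than $K$ cells by $C\mathcal E(Y)/K$. The second bounds that of the terms involving some $\phi_l$, $l>K$, by $\eta_K\mathcal E(Y)$. The remaining terms are a finite linear combination of sums $I(t,\phi)$ with $t$ as in (2).

Finally $\|t\|^2=\mathbb E[Y I(t,\phi)]$, so $\|t\|=O(1)$ by (1). ∎

**Lemma 4.** *(a) For each bounded centred function $\phi$ of one cell, there are bounded $\omega_0,\omega_1$ such that $\mathbb E[f\phi]=\mathbb E[\omega_0\,\partial f+\omega_1\nabla f]$ for all $f$.*

*(b) Let $H$ be a random $N\times N$ matrix with $\mathbb E\|H\|_{\rm op}^2\to0$. Let $\phi_1,\dots,\phi_k$ be bounded, with $\phi_3,\dots,\phi_k$ centred. Consider the array $\mathbb E[H_{j_1j_2}\prod_i\phi_i(\xi_{j_i})]$ on distinct indices. Each of its flattenings that separates slots 1 and 2 tends to zero in operator norm.*

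*Proof.* (a) Write $\phi=\bar\phi+\phi'$ with $\bar\phi=\mathbb E[\phi\mid\lambda]$. Summation by parts gives $\mathbb E[f\phi']=\mathbb E[\omega\nabla f]$, where

$$\omega(\lambda,i)=\sum_{k>i}\phi'(\lambda,k)\,p_\lambda(k)/p_\lambda(i)$$

is bounded. For $\bar\phi$, integrate by parts on $\Lambda$ with $\omega_0(\lambda)=\int_\lambda^{\max\Lambda}\bar\phi$, and use $\frac d{d\lambda}\mathbb E[f\mid\lambda]=\mathbb E[\partial f+\nabla f\mid\lambda]$. Then $\omega_1=\omega+\omega_0$.

(b) Test the flattening against unit arrays $a$ and $b$, each supported on tuples with distinct entries. Let $A$ be a uniformly random set of cells. The indicator that the two tuples are disjoint equals $2^k$ times the probability that the first lies in $A$ and the second in $A^c$.

The bilinear form is therefore $2^k\mathbb E[\alpha^\top H\beta]$. Here $\alpha_j$ is the sum of $a\prod\phi_i$ over tuples in $A$ with $j_1=j$, the product running over the first group of slots. The vector $\beta$ is defined likewise from $b$, $A^c$ and $j_2$.

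Given $A$, these vectors are independent, and by (1) their second moments are bounded. Cauchy–Schwarz bounds the form by $C(\mathbb E\|H\|_{\rm op}^2)^{1/2}$. ∎

#### Flattening the prior

The next lemma is the central step.

**Lemma 5.** *Let $Y\in\mathcal G$ with $\mathbb E[Y\mid\lambda]=0$. Let $\eta>0$, $\delta\in(0,1]$ and $\Omega=\{0\le S\le\delta\}$. Every subsequence has a further subsequence along which the following holds. There are probability measures $\tilde{\mathbb P}$, with uniformly bounded densities of the form $\pi_n(\lambda)\mathbb I_\Omega$ with respect to $\mathbb P$, under which*

$$\limsup d(Y\mid\kappa)\le3\eta .$$

*Proof.* **The direction.** The functions $\mathbb E[\psi(\lambda_1)\mid\kappa_1]$, with $\psi$ bounded, are dense in $L_2(\kappa_1)$. Indeed, if $f$ is orthogonal to them all, the power series $\sum f(k)\lambda^k/k!$ vanishes almost everywhere on $\Lambda$, so $f=0$.

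Put $g=\mathbb E[Y\mid\kappa]$. Approximate $g$ by a finite sum of terms $I(t,\phi)$ in which the $\phi_i$ are functions of the count. Approximate each $\phi_i$ by $\mathbb E[\psi_i(\lambda_1)\mid\kappa_1]$, with $\psi_i$ bounded and centred. Let $F$ be the corresponding sum of terms $I(t,\psi)$.

Then $F\in\mathcal G$ is a function of $\lambda$ alone, so $\mathbb EYF=0$. By (1), we can arrange that $G=\mathbb E[F\mid\kappa]$ satisfies $\limsup\|g-G\|_{L_2}\le\eta$.

**The Gaussian limit.** Pass to a subsequence along which all covariances converge, and mark the Gaussian limits with a star. The vector $O=(g_*,G_*,S_*)$ is independent of $(Y_*-g_*,F_*-G_*)$. Put

$$v=\mathbb EY_*^2,\qquad s^2=\mathbb EF_*^2,\qquad a^2=\mathbb EG_*^2,\qquad h=\mathbb Eg_*G_* .$$

Then $\operatorname{Var}(F_*-G_*)=s^2-a^2$ and $\operatorname{Cov}(Y_*-g_*,F_*-G_*)=-h$.

Suppose first that $h\ne0$, so that $0<a^2<s^2$. For $\theta\in(0,1)$, reweight the limit law by $\pi_\theta(F_*)=\exp(\theta F_*^2/2s^2)$, and write $\mathbb E_\theta$ for the new expectation. The new law is centred Gaussian. The variance of $F_*$ becomes $s^2/(1-\theta)$, and conditional laws given $F_*$ are unchanged. Since $Y_*$ is independent of $F_*$, it keeps variance $v$. Completing the square gives

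$$\mathbb E_\theta[F_*\mid O]=\frac{s^2\,G_*}{s^2-\theta(s^2-a^2)} .$$

Regressing $Y_*-g_*$ on $F_*-G_*$, we obtain

$$\mu:=\mathbb E_\theta[Y_*\mid O]=g_*-\frac{\theta h\,G_*}{s^2-\theta(s^2-a^2)}=\Big(g_*-\frac h{a^2}G_*\Big)+O(1-\theta)\,G_* .$$

The bracket is the residual of $g_*$ on $G_*$, so its variance is at most $\eta^2$. It is uncorrelated with $G_*$ and with $F_*-G_*$. Hence it is independent of $F_*$ and unaffected by the reweighting. Since $\mathbb E_\theta G_*^2=O((1-\theta)^{-1})$, we can fix $\theta$ with $\mathbb E_\theta\mu^2\le2\eta^2$.

If $h=0$, take $\pi_\theta\equiv1$. Then $\mu=g_*$ and $\mathbb E\mu^2\le\mathbb E(g_*-G_*)^2\le\eta^2$.

In both cases, the reweighted law of $Y_*$ given $O$ is $\mathcal N(\mu,v-\mathbb E_\theta\mu^2)$. Its squared $\mathcal W_2$ distance to $\mathcal N(0,v)$ is at most $\mu^2+\mathbb E_\theta\mu^2$.

On $\{0\le S_*\le\delta\}$ we have $S_*^2\le1\le\mathbb E_\theta S_*^2$. Gaussian regression then gives $\mathbb E_\theta[\mu^2\mid S_*]\le\mathbb E_\theta\mu^2$. So, conditionally on this event, the expected squared distance is at most $4\eta^2$.

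Now replace $\pi_\theta$ by $\pi=\min(\pi_\theta,K)$. By dominated convergence, the expected squared distance is at most $5\eta^2$ for a large constant $K$.

**Return to finite $n$.** Let $\tilde{\mathbb P}$ have density proportional to $\pi(F)\mathbb I_\Omega$. The normalizing constant has a positive limit, so the densities are bounded.

Let $\Gamma_n$ be the law under $\mathbb P$ of $(Y-g,F-G)$ given $\kappa$. By Lemma 2, $\Gamma_n$ converges in probability to its Gaussian limit, and $(g,G,S)\to O$ in law. Since $\pi$ is continuous with values in $[1,K]$, both $\mathbb E[\pi(F)\mid\kappa]$ and the $\tilde{\mathbb P}$-law of $Y$ given $\kappa$ are continuous functions of $(\Gamma_n,g,G)$, for the $\mathcal W_2$ topology.

The squared distance of that law to $\mathcal N(0,v)$ is at most $2K\mathbb E[Y^2\mid\kappa]+2v$, which is uniformly integrable. Also $S_*$ has no atoms. Hence the $\tilde{\mathbb P}$-expected squared distance converges to its Gaussian value, which is at most $5\eta^2$. ∎

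### 5.2 Proof of Theorem 1

Put $e_m=\Delta_m(\mathcal L)/\sqrt n$, so that $e_n=\sqrt n(\hat R_{\rm loo}-R_Q(X_{1:n}))$. By Lemma 1, $\|e_n\|_{L_2}$ is bounded uniformly in $Q$. It remains to show that $\inf_\Pi d(e_n\mid X_{1:n})\to0$. It suffices to show that, along any subsequence, the lower limit is arbitrarily small.

**Step 1: reduction to cells.** Fix $\eta$ and grids as in $H_4$. We only use laws $Q$ whose density is constant on cells, and we write $q_j$ for the cell masses.

The function $\bar{\mathcal L}=\mathbb E[\mathcal L(Z;D)\mid\mathcal C]$ does not depend on $q$. Its differences are the conditional expectations of those of $\mathcal L$. Its operators are conditional expectations of compressions of those of $\mathcal L$. By Jensen's inequality, it satisfies $H_0$–$H_3$. The first two bounds of $H_5$ are inherited in the same way.

By Lemma 1 applied to $\mathcal L-\bar{\mathcal L}$, replacing $\mathcal L$ by $\bar{\mathcal L}$ changes $e_n$ by at most an absolute constant times $\eta$. Given their cells, the positions of the observations are independent of $q$, so they do not affect the posterior law of the new error.

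We may therefore assume that $\mathcal L(z;D)=\ell_j(\kappa)$, where $j$ is the cell of $z$ and $\kappa$ is the vector of cell counts of $D$. From here on, constants may depend on $M$.

**Step 2: a Poisson sample.** Put $q=\lambda/\lambda_+$. Then $|Nq_j-1|\le\epsilon$, so $q$ defines a law $Q\in\mathcal B_n$. Given $\lambda$, draw $X_1,X_2,\dots$ from $Q$, and independently draw $\nu$ from the Poisson law with mean $\lambda_+$. The counts $\kappa$ of $X_{1:\nu}$ then follow the Poisson model.

Redefine $\ell(\kappa)=0$ when $\sum\kappa_j\notin[n/2,2n]$, and put $J_{ij}=\nabla_j\ell_i$. Then

$$\mathbb E\Big[\sum_j\ell_j^4+\sum_{i,j}J_{ij}^2+\sum_{i,j,k}(\nabla_kJ_{ij})^2\Big]=O(n),\qquad\mathbb E\|J\|_{\rm op}^2=o(n).\tag{3}$$

Indeed, given $\lambda$ and $\nu=m\in[n/2,2n-2]$, these bounds are $H_1$–$H_3$. The other values of $\nu$ have exponentially small total probability, because $5n/6\le\lambda_+\le7n/6$. Given such a value, the expectations are at most polynomial in $n$, by $H_1$ and $q_j\ge1/(2N)$.

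**Step 3: the error belongs to $\mathcal G$.** For bounded functions $u_j(\kappa)$, put

$$\operatorname{div}u=\sum_j\big[\kappa_ju_j(\kappa-1_j)-\lambda_ju_j(\kappa)\big].$$

The Mecke identity $\mathbb E[\kappa_jh(\kappa-1_j)\mid\lambda]=\lambda_j\mathbb E[h(\kappa)\mid\lambda]$ (see [12]) and direct calculation give

$$\mathbb E[f\operatorname{div}u\mid\lambda]=\sum_j\lambda_j\mathbb E[u_j\nabla_jf\mid\lambda],\qquad\nabla_j\operatorname{div}u=u_j+\operatorname{div}\nabla_ju,\qquad\partial_j\operatorname{div}u=-u_j .\tag{4}$$

Consequently $\mathbb E[\operatorname{div}u\mid\lambda]=0$, and

$$\mathbb E(\operatorname{div}u)^2=\mathbb E\sum_j\lambda_ju_j^2+\mathbb E\sum_{i,j}\lambda_i\lambda_j\nabla_iu_j\nabla_ju_i\le C\,\mathbb E\Big[\|u\|^2+\sum_j\|\nabla_ju\|^2\Big].\tag{5}$$

Let $r=n^{-1}\mathbb E\sum_j\lambda_j\ell_j$, which is bounded. Take $u_j=(\ell_j-r)/\sqrt n$ and $Y=\operatorname{div}u$. Applying (5) to each $\nabla_ju$, and using (3) and (4), gives $\mathcal E(Y)=O(1)$.

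By (4), the array (2) equals

$$\sum_{i\le k}\mathbb E\Big[u_{j_i}\,\lambda_{j_i}\nabla\phi_i(\xi_{j_i})\prod_{l\ne i}\phi_l(\xi_{j_l})\Big].$$

For $k=1$ its entries are at most $C\max_j\mathbb E|u_j|=O(n^{-1/4})$.

For $k\ge2$, fix a flattening and a term $i$, and choose a slot $l$ in the group not containing $i$. Apply Lemma 4(a) in cell $j_l$. This replaces $u_{j_i}$ by $J_{j_ij_l}/\sqrt n$, and $\phi_l$ by a bounded function. By Lemma 4(b) and (3), the flattening tends to zero. Lemma 3 now gives $Y\in\mathcal G$.

Next put

$$V=\sum_j\lambda_ju_j=\lambda_+\big(R_Q(X_{1:\nu})-r\big)/\sqrt n .$$

It is centred, and $\mathcal E(V)\le\mathbb E\|u\|^2+C\mathbb E\|J\|_{\rm op}^2=o(n)$. By Lemma 3, $R_Q(X_{1:\nu})-r\to0$ in $L_2$. This difference is bounded in $L_4$, so it also tends to zero in $L_3$. Since $(\nu-\lambda_+)/\sqrt n$ is bounded in $L_6$,

$$Y-e_\nu=\frac{\nu-\lambda_+}{\sqrt n}\,\big(R_Q(X_{1:\nu})-r\big)\to0\quad\text{in }L_2 .\tag{6}$$

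**Step 4: return to sample size $n$.** We have the identity

$$\Delta_{m+1}(\mathcal L)-\Delta_m(\mathcal L)=\mathcal L(X_{m+1};X_{1:m})-R_Q(X_{1:m+1})+\Delta_m(\nabla_{X_{m+1}}\mathcal L).$$

Apply Lemma 1 given $X_{m+1}$, together with $H_1$ and $H_2$. Uniformly in $Q$ and in $n\le m\le n+\sqrt n$,

$$\|e_{m+1}-e_m\|_{L_2}\le C/\sqrt n .\tag{7}$$

Take $\tilde{\mathbb P}$ from Lemma 5. Its density depends only on $(\lambda,\nu)$. So, under $\tilde{\mathbb P}$ and given $(\lambda,\nu)$, the $X_i$ are still i.i.d. with law $Q$. The law of $Q$ under $\tilde{\mathbb P}$ is our prior for the experiment of size $n$.

On $\Omega$ we have $n\le\nu\le n+\delta\sqrt n$. By (6) and (7), $\|Y-e_n\|_{L_2(\tilde{\mathbb P})}\le C\delta+o(1)$. The law of $Y$ given $X_{1:\nu}$ equals its law given $\kappa$, and $X_{1:n}$ is a function of $X_{1:\nu}$. Along the subsequence of Lemma 5, it follows that

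$$d(e_n\mid X_{1:n})\le d(Y\mid\kappa)+C\delta+o(1)\le3\eta+C\delta+o(1).$$

Choose $\eta$ small, and then $\delta$ small. ∎

### 5.3 Proof of Theorem 2

Step 1 above leaves $\bar R_Q$ unchanged. By the last part of $H_5$, it changes $\sqrt n\hat R_{\rm loo}=e_n+\sqrt nR_Q(X_{1:n})$ by at most an absolute constant times $\eta$. We therefore keep the setting and notation of Section 5.2.

As in Step 2, $H_5$ gives

$$\sum_j\mathbb E(\nabla_jV)^4=O(1/n),\qquad\mathbb E\|(\nabla_i\nabla_jV)_{i,j}\|_{\rm op}^2\to0 .$$

Since $\partial_jV=u_j$, we get $\mathcal E(V)=O(1)$. Consider the arrays (2) for $V$. For $k=1$, Lemma 4(a) shows that the entries tend to zero uniformly.

For $k\ge2$, apply Lemma 4(a) in one slot from each group of the flattening. The matrices that appear are $(\partial_i\partial_jV)=0$, $(\partial_i\nabla_jV)=J/\sqrt n$, its transpose, and $(\nabla_i\nabla_jV)$. Lemmas 4(b) and 3 give $V\in\mathcal G$.

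Put $U_m=e_m+m(R_Q(X_{1:m})-r)/\sqrt n$. Then $U_n=\sqrt n(\hat R_{\rm loo}-r)$ and $U_\nu=\operatorname{div}u+V\in\mathcal G$. By $H_5$, the bound (7) also holds for $U_m$. Define

$$S'=S-\mathbb E[S\mid\lambda],\qquad c=\mathbb E[U_\nu S'],\qquad Y'=U_\nu-\mathbb E[U_\nu\mid\lambda]-cS' .$$

Here $\mathbb ES'^2=1$ and $c$ is bounded. Thus $Y'\in\mathcal G$, $\mathbb E[Y'\mid\lambda]=0$ and $\mathbb EY'S'=0$. Take $\tilde{\mathbb P}$ from Lemma 5 applied to $Y'$.

In $L_2(\tilde{\mathbb P})$, the variable $Y'$ is within $C\delta$ of $U_n$ plus a function of $\lambda$. Centring given $\lambda$ yields

$$\big\|Y'-\tilde{\mathbb E}[Y'\mid\lambda]-(U_n-\mathbb E_QU_n)\big\|_{L_2(\tilde{\mathbb P})}\le C\delta .$$

By $H_5$, $U_n-\mathbb E_QU_n=\sqrt n(\hat R_{\rm loo}-\bar R_Q)+O(n^{-1/2})$. It remains to show that

$$\tilde{\mathbb E}[Y'\mid\lambda]=\frac{\mathbb E[Y'\mathbb I_\Omega\mid\lambda]}{\mathbb P(\Omega\mid\lambda)}\to0\quad\text{in }L_2(\tilde{\mathbb P}).$$

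By Lemma 2(b), the law of $(Y',S')$ given $\lambda$ converges to a product of centred Gaussians. Given $\lambda$, the event $\Omega$ says that $S'$ lies in an interval of length $\delta$, whose left endpoint $-\mathbb E[S\mid\lambda]$ is bounded in probability. So the numerator tends to zero in probability, and the denominator is bounded away from zero in probability.

The density of $\tilde{\mathbb P}$ is bounded, so $Y'^2$ is uniformly integrable under $\tilde{\mathbb P}$. This gives convergence in $L_2(\tilde{\mathbb P})$. Conclude as in Step 4. ∎

### 5.4 Proof of Proposition 1

Under $\Pi_n$, we have $\sqrt n(T_n-R)=A+\sqrt{v_n}\zeta_n+\rho$. Here $A=\sqrt n(T_n-\hat R_{\rm loo})$ is independent of $\zeta_n$, and $\|\rho\|_{L_2}\to0$.

For (a), we may assume $A\in L_2$. The prior average of the normalized difference of risks is $\mathbb EA^2+2\mathbb EA\rho\ge-\mathbb E\rho^2$. Both claims follow.

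For (b), $w$ is uniformly continuous, so $\rho$ can be ignored. For every real $a$, we have $\mathbb Ew(|a+\sqrt{v_n}\zeta_n|)\ge\mathbb Ew(\sqrt{v_n}|\zeta_n|)$.

For (c), we may assume $v_n\to v>0$. Enlarge the rescaled interval by $\eta$ at each end. Independence and the concavity of $\Phi$ on $[0,\infty)$ give

$$1-\alpha-o(1)\le2\Phi\Big(\frac{\sqrt n\,\mathbb E|I_n|+2\eta}{2\sqrt{v_n}}\Big)-1 .$$

Let $n\to\infty$ and then $\eta\to0$. ∎

### 5.5 Proof of Proposition 2

(a) Conditions $H_0$, $H_1$ and $H_4$ are immediate. With $J_{ij}=\nabla_j\ell_i$ as above, we prove that for every count vector $\kappa$,

$$\|J\|_{\rm op}\le C,\qquad\sum_{i,j,k}(\nabla_kJ_{ij})^2\le CN .$$

These bounds imply $H_2$ and $H_3$.

The matrix $B=(x_i^\top x_j/(n\tau))$ has bounded operator norm. For real weights $\kappa\ge0$, the fitted values $f_i=x_i^\top\hat\beta$ solve

$$f=-B\,(\kappa\,\Psi'(f)),\tag{8}$$

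with products taken coordinatewise. For a diagonal matrix $W\succeq0$, put

$$\Gamma_W=(I+BW)^{-1}B=B^{1/2}(I+B^{1/2}WB^{1/2})^{-1}B^{1/2}.$$

Both $\Gamma_W$ and $\Gamma_WW\Gamma_W$ lie between $0$ and $B$. Hence $\|\Gamma_W\|_{\rm op}+\|W^{1/2}\Gamma_W\|_{\rm op}\le C$, uniformly in $W$.

**First differences.** For $t\in[0,1]$, let $A(t)$ be the matrix with columns $a_j(t)=f(\kappa+t1_j)-f(\kappa)$. Let $W=\operatorname{diag}(\kappa\Psi''(f))$, and let $W_{j,t}$ be the same matrix at $\kappa+t1_j$. Differentiating (8) gives $\dot a_j=-\Psi_j'\,\Gamma_{W_{j,t}}1_j$. So $\|\dot a_j\|,\|a_j\|\le C$.

Because $|\Psi'''|\le C\Psi''$, a bounded change of argument changes $\Psi''$ by a bounded factor. Thus $W\preceq CW_{j,t}$, and

$$\|W^{1/2}\dot a_j\|+\|W^{1/2}a_j\|\le C .\tag{9}$$

The resolvent identity gives $\dot a_j=-\Psi_j'\,\Gamma_W1_j-\Gamma_W(W_{j,t}-W)\dot a_j$. Also $|(W_{j,t}-W)_{ii}|\le C\,\mathbb I(i=j)+CW_{ii}|A_{ij}|$. Therefore

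$$\dot A=-\Gamma_W\Theta-\Gamma_WW^{1/2}E,$$

where $\Theta$ is a bounded diagonal matrix and $|E_{ij}|\le CW_{ii}^{1/2}|A_{ij}\dot A_{ij}|$. For any vector $b$, Cauchy–Schwarz and (9) give

$$\|Eb\|^2\le C\sum_i\Big(\sum_jA_{ij}^2\Big)\Big(\sum_jW_{ii}\dot A_{ij}^2b_j^2\Big)\le C\|A\|_{\rm op}^2\|b\|^2 .$$

So $\|\dot A\|_{\rm op}\le C(1+\|A\|_{\rm op})$. By Gronwall's lemma, $A:=A(1)$ has bounded operator norm.

Now $J_{ij}=L'(y_i,f_i)A_{ij}+O(A_{ij}^2)$. The matrix $(A_{ij}^2)$ has bounded row and column sums. Hence $\|J\|_{\rm op}\le C$.

**Second differences.** Fix $j,k$. Put $\kappa'=\kappa+1_j+1_k$ and $\tilde f=f+a_j+a_k$. Combining (8) at $\kappa$, $\kappa+1_j$ and $\kappa+1_k$ gives $\tilde f+B(\kappa'\Psi'(\tilde f))=B\rho$, where

$$|\rho_i|\le CW_{ii}|A_{ij}A_{ik}|+C\,\mathbb I(i=j)|A_{jk}|+C\,\mathbb I(i=k)|A_{kj}| .$$

Subtract (8) at $\kappa'$. The mean value theorem gives $\tilde f-f(\kappa')=\Gamma_{W'}\rho$ for a diagonal matrix $W'$. All arguments are within $O(1)$ of those at $\kappa$, so $W\preceq CW'$. Hence

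$$\|\nabla_j\nabla_kf\|^2\le C\Big(\sum_iW_{ii}A_{ij}^2A_{ik}^2+A_{jk}^2+A_{kj}^2\Big).$$

By (9) and $\|A\|_{\rm op}\le C$, the sum of the right side over $j,k$ is at most $CN$. Finally,

$$|\nabla_kJ_{ij}|\le C|\nabla_j\nabla_kf_i|+C|A_{ij}A_{ik}|,\qquad\sum_{i,j,k}A_{ij}^2A_{ik}^2\le CN .$$

This proves (a).

(b) Draw $N=Mn\ge p+2$ points from $P$. For their empirical law, both distances in the statement have expectation at most $C\sqrt{(p+2)/N}$. These are the standard bounds for VC classes and for sub-Gaussian second moment matrices [22].

Fix $M$ large, and a realization for which both distances are at most $\epsilon/2$. Distinguish repeated points by their indices, which can only help a competitor. A sufficiently small fixed likelihood ratio ball around this empirical law lies in the stated neighbourhood. Apply (a), Theorem 1 and Proposition 1 to that ball. ∎

### 5.6 Proof of Proposition 3

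Conditions $H_0$ and $H_1$ are clear. We may draw all points from $Q$. We use Stone's lemma [7]: among distinct points of $\mathbb R^d$, each is one of the $K$ nearest neighbours of at most $C_dK$ others.

**Stability.** Pool $D$ with $s\le8$ further points, and join each point to its $k+8$ nearest neighbours. This graph has bounded degree, so it has $O(n)$ connected subsets of size $s$. By exchangeability, the further points form a connected subset with probability $O(n^{1-s})$.

If $\nabla_X\mathcal L(Z;D)\ne0$, then $X$ is joined to $Z$. If $\nabla_X\nabla_{X'}\mathcal L(Z;D)\ne0$, then both $X$ and $X'$ are. The cases $s=2,3$ give $H_2$. Writing $(\nabla_XR_Q)^4$ as an integral over four test points, the case $s=5$ gives $\mathbb E(\nabla_XR_Q)^4=O(n^{-4})$.

For any kernel $a$,

$$\|a\|_{\rm op}^4\le\int a(z,x)\,a(z',x)\,a(z',x')\,a(z,x')\,dP^4 .$$

The cases $s=4$ and $s=8$ therefore give $\mathbb E\|\nabla\mathcal L\|_{\rm op}^4=O(n^{-3})$ and $\mathbb E\|\nabla^2R_Q\|_{\rm op}^4=O(n^{-7})$. This proves $H_3$ and the first two parts of $H_5$.

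**Resolution.** Fix $t\in(0,1)$. Split the sample space into at most $Ct^{-d}n$ boxes, each with constant label and diameter at most $tn^{-1/d}$. Cut each box into cells of mass $1/(Mn)$, and group the remainders into exceptional cells. For large $M$, the exceptional cells have total mass at most $t$.

Take $Z$ and $m+1$ sample points, and redraw each within its cell. Let $\mathsf E$ be the event that this changes the label of $Z$, the ordered list of its $k+1$ nearest neighbours, or their labels.

Outside $\mathsf E$, the losses at $Z$ after deleting at most one sample point are all unchanged. At most $2k$ deletions affect the loss in either configuration. By exchangeability, the left side of $H_4$ is at most $C\mathbb P(\mathsf E)$.

For $A\ge1$, the event $\mathsf E$ implies one of the following.

1. The point $Z$, or a listed neighbour before or after redrawing, lies in an exceptional cell. By Stone's lemma and exchangeability, this has probability at most $Ct$.
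2. The $(k+1)$th neighbour is farther than $An^{-1/d}$. Cover the cube by $O(n/A^d+1)$ disjoint sets of this diameter. The set containing $Z$ holds at most $k$ other points. By exchangeability, this has probability at most $C/A^d+o(1)$.
3. A sample point lies within $An^{-1/d}$ of $Z$, and the distance from $Z$ to another differs from it by at most $4tn^{-1/d}$. Since the density is bounded, this has probability at most $CA^{2d-1}t$.

Indeed, if the first two fail, consider the first position at which the two lists differ. The two points in that position exchange their order, and each distance moves by at most $2tn^{-1/d}$. Taking $A$ large and then $t$ small proves $H_4$.

For the last part of $H_5$, let $X^*$ be a redraw of $X$ within its cell. Put $\beta=\nabla_XR_Q-\nabla_{X^*}R_Q$, evaluated at a sample of size $m-1$, where the preceding bounds also hold. Since the loss takes values in $\{0,1\}$, $H_4$ gives $\|\beta\|_{L_1}\le C\eta^2/n$. We also have $\|\beta\|_{L_4}\le C/n$. The conditional Efron–Stein inequality and interpolation yield

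$$n\,\mathbb E\operatorname{Var}(R_Q(D)\mid\mathcal C)\le nm\,\|\beta\|_{L_1}^{2/3}\|\beta\|_{L_4}^{4/3}\le C\eta^{4/3}.$$

The constant does not depend on the grid, so this is arbitrarily small. ∎
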